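\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mbz}{\mathbb Z}
\newcommand{\mbq}{\mathbb Q}
\newcommand{\mbc}{\mathbb C}
\newcommand{\mbp}{\mathbb P}
\newcommand{\mco}{\mathcal O}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\ra}{\rightarrow}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}

\begin{document}
\title[Unboundedness of 3-connected complex manifolds]
{Unboundedness of 3-connected complex manifolds by smoothing and surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Euler numbers of 3-connected compact complex $n$-folds are unbounded for $n=5$ and for every $n \geq 7$. For $n=4$ and $n=6$ we prove unboundedness for manifolds with $b_1=b_2=b_3=0$. In particular, infinitely many connected sums of quaternionic projective planes have the rational cohomology rings of compact complex 4-folds. The examples come from smoothing a normal crossing variety and replacing an elliptic curve by a Hopf manifold.
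\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

A connected manifold is \emph{$k$-connected} if its homotopy groups $\pi_1, \dots, \pi_k$ vanish. A 2-connected compact complex manifold of positive dimension is never K\"ahler. The classical examples are products of two odd-dimensional spheres (\cite{CaEc}) and their generalizations (\cite{Me}). They can be as highly connected as one likes, but their topological Euler number $e$ is zero. Clemens and Friedman found 2-connected 3-folds with unbounded Euler number, namely connected sums of copies of $S^3 \times S^3$ (\cite{Fr}, see also \cite{LuTi}). These are not 3-connected. The complex structure on $S^6$, found recently by Alp\"oge with Claude (see \cite{En}), gives 3-connected examples $(S^6)^r$ with $e \neq 0$, but only one value of $e$ in each dimension $3r$.

Almost complex manifolds are far more plentiful. For example, the 3-connected 8-manifold
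$$M_{a,b} = a\,\HP^2 \,\#\, b\,\overline{\HP^2}$$
is almost complex exactly when $(a,b) = (4l+3, 2l+1)$ for some $l \geq 0$ (\cite[\S 6.1]{Mi}, see also \cite{Su}). Yau's Problem 52 (\cite{Ya}) predicts that every closed almost complex manifold of real dimension at least six is complex. So one expects the Euler numbers of 3-connected compact complex $n$-folds to be unbounded for each $n \geq 4$. We know of no family in the literature that confirms this in any dimension, even if 3-connectedness is weakened to $b_1=b_2=b_3=0$. We prove:

\begin{theorem}\label{main}
For every $n \geq 4$, there are compact connected complex $n$-folds with $b_1=b_2=b_3=0$ and arbitrarily large $|e|$. Moreover:
\begin{enumerate}
\item If $n \neq 4, 6$, they can be chosen 3-connected.
\item If $n = 4$ or $6$, they can be chosen with fundamental group $\mbz/2$.
\item For every $k \geq 1$, there is a compact complex 4-fold with the rational cohomology ring of $M_{16k-1,\,8k-1}$. It has Euler number $24k$ and signature $8k$.
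\end{enumerate}
\end{theorem}

For $n=4$ and $n=6$ this falls short of 3-connectedness, and we do not obtain complex structures on the manifolds $M_{a,b}$ themselves.

The closest earlier work is that of J. Viaclovsky (\cite{Vi}), who obtains complex structures on $S^6$ and on connected sums of $S^3 \times S^3$ from an automorphism of a $K3$ surface. He glues the two ends of a family of annuli, and then replaces an elliptic curve by a Hopf surface, generalizing a construction of H. Tsuji (\cite{Ts}). Both operations below are his in dimension three. We carry them out in higher dimensions, where a new feature appears: if the annuli degenerate along an ample divisor, then this divisor controls the Euler number and has no effect on the homology in low degrees. In dimensions four and six we also divide by a free involution. The topological idea of surgery on a mapping torus with very little homology goes back to Cappell and Shaneson (\cite{CaSh}).

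The following theorem summarizes the construction. Here $\Lambda$ is $\mbz$ or $\mbq$.

\begin{theorem}\label{tool}
Let $D$ be a connected projective manifold of dimension $n-1 \geq 3$, and let $\varphi$ be an automorphism of $D$ with a fixed point $o$. Let $M$ be a line bundle such that $L = M \otimes \varphi^* M^{-1}$ is ample, and let $F \in |L|$ be a smooth divisor with $o \notin F$. Then there is a compact connected complex $n$-fold $X$ such that
\begin{enumerate}
\item $e(X) = e(F)$.
\item $\pi_1(X)$ is the quotient of $\pi_1(D,o)$ by the relations $\varphi_*(a) = a$.
\item If $1-\varphi_*$ is bijective on $H_j(D,\Lambda)$ for $j=1,2,3$, then
$$H_1(X,\Lambda) = H_2(X,\Lambda) = 0$$
and $H_3(X,\Lambda)$ is a quotient of $H_1(D,\Lambda)$.
\end{enumerate}
\end{theorem}

Section \ref{quick} applies this in dimension five. Sections \ref{prelim}--\ref{chern} prove Theorem \ref{tool}, and Sections \ref{k3} and \ref{abel} deduce Theorem \ref{main}. A reader who wants only the 3-connected examples can pass directly from Section \ref{quick} to Section \ref{k3}.

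\section{A quick example}\label{quick}

We use an automorphism found by C. McMullen.

\begin{theorem}[see {\cite[\S 1.2 and \S 7]{Vi}}]\label{mcm}
There are a projective $K3$ surface $S$ and an automorphism $g$ of $S$ such that $1-g^*$ is bijective on $H^2(S,\mbz)$.
\end{theorem}

Since $\det(1-g^*) = \pm 1$, the characteristic polynomial of $g^*$ is not divisible by $x+1$. So $g$ does not act by $-1$ on $H^2(S,\mco_S)$. Its holomorphic Lefschetz number is therefore non-zero, and $g$ has a fixed point $o_S$. Also $1-g^*$ is an automorphism of the Hodge structure $H^2(S,\mbz)$, so it is bijective on $\Pic(S)$.

Take a very ample line bundle $L_S$ on $S$ with $L_S^2 = d$, and write $L_S = M_S \otimes g^*M_S^{-1}$. Let
$$D = S \times S, \quad \varphi = g \times g, \quad o = (o_S,o_S), \quad M = M_S \boxtimes M_S.$$
Then $L = L_S \boxtimes L_S$ is very ample, and we let $F$ be a general member of $|L|$. The manifold $D$ is simply connected, $H_3(D,\mbz)=0$, and $1-\varphi_*$ is bijective on $H_2(D,\mbz) = H_2(S,\mbz)^{\oplus 2}$. By Theorem \ref{tool} and the Hurewicz theorem, $X$ is a 3-connected complex 5-fold. Its Euler number is
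$$e(X) = e(F) = -c_2(D)\cdot L^2 - L^4 = -48d - 6d^2,$$
and $d$ can be arbitrarily large.

\section{Notations and preliminaries}\label{prelim}

Until the end of Section \ref{chern}, the data $D,\varphi,o,M,L,F$ are as in Theorem \ref{tool}, and $m = n-1$ is the dimension of $D$. Homology has coefficients in $\Lambda$ unless others are shown. For a map $A \ra B$, we write $H_j(B,A)$ for the homology of its mapping cylinder relative to $A$.

Let $\theta$ be a section of $L$ with divisor $F$. Fix a real-analytic Hermitian metric on $M$. One gets such a metric by writing $M$ as a quotient of two very ample bundles. Fix $t \neq 0$ such that $|t\theta| < 1/4$ on $D$, and consider
$$W = \{ (p,x,y) \mid p \in D,\ x \in M_p,\ y \in M^{-1}_{\varphi(p)},\ xy = t\theta(p),\ |x|<2,\ |y|<2 \}.$$
This is a smooth $n$-fold because $d\theta \neq 0$ along $F$. Its open subsets $\{|x|>1/2\}$ and $\{|y|>1/2\}$ are disjoint. They are mapped isomorphically onto the annulus bundle $\{1/2<|x|<2\} \subset M$ by
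$$(p,x,y) \mapsto (p,x) \quad \text{and} \quad (p,x,y) \mapsto (\varphi(p), y^{-1})$$
respectively. Identifying them, we get a complex manifold $V$ (compare \cite[\S 2]{Vi}).

Let $\Sigma$ be the unit circle bundle of $M$ and let
$$Q = \{|x| \leq 1,\ |y| \leq 1\} \subset W.$$
The boundary of $Q$ consists of two copies $\{|x|=1\}$ and $\{|y|=1\}$ of $\Sigma$, and $V$ is the result of gluing them together. So $V$ is compact and connected.

\begin{remark}
For $t=0$, the same formulas give the $\mbp^1$-bundle $\mbp(\mco_D \oplus M)$ with its zero section glued to its section at infinity by $\varphi$. Thus $V$ is a smoothing of a normal crossing variety with double locus $D$.
\end{remark}

The circle acts holomorphically on $V$ by
\begin{equation}\label{action}
a \cdot (p,x,y) = (p, ax, a^{-1}y).
\end{equation}
The fixed locus $\{x=y=0\}$ is a copy of $F$, with normal weights $1$ and $-1$. Since $\theta(o) \neq 0$, the fiber $Q_o$ of $Q$ over $o$ is an annulus. Since $\varphi(o)=o$, it closes up to an elliptic curve $E \subset V$.

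Let $T = D \times [0,1]/\big((p,1) \sim (\varphi(p),0)\big)$ be the mapping torus of $\varphi$, and let $T_o \subset T$ be the circle given by $o$. We compare $V$ with $T$ by the map
$$f : V \ra T, \qquad f(p,x,y) = \left[ p,\ \frac{1-|x|}{2-|x|-|y|} \right] \quad \text{for } (p,x,y) \in Q.$$
It sends $E$ onto $T_o$.

\section{Homology groups of the smoothing}\label{homology}

The ampleness of $F$ enters through the following lemma.

\begin{lem}\label{lef}
The projection $Q \ra D$ induces an isomorphism of fundamental groups, and $H_j(D,Q)=0$ for $j \leq n$.
\end{lem}
\begin{proof}
The subset $\{x=0\}$ has real codimension two in $Q$, and its complement deformation retracts onto $\{|x|=1\} = \Sigma$. So $\pi_1(\Sigma) \ra \pi_1(Q)$ is surjective. The fiber of $\Sigma$ over a point of $F$ bounds the disk $\{y=0\}$ over that point. Hence the surjection factors through $\pi_1(D)$. The composite $\pi_1(D) \ra \pi_1(Q) \ra \pi_1(D)$ is the identity, which proves the first assertion.

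Keep $p$ and the directions of $x$ and $y$ fixed, and change $|x|$ and $|y|$ so that their product stays constant while $|x|^2-|y|^2$ goes linearly to zero. A coordinate that is zero stays zero, so this deformation is well defined and continuous. It retracts $Q$ onto $\{|x|=|y|\}$, which we identify with
$$Q' = \{ (p,x) \in M \mid |x|^2 = |t\theta(p)| \}.$$
Let $Q'' = \{ (p,x) \in M \mid |x|^2 \leq |t\theta(p)| \}$. The projection $Q'' \ra D$ is a homotopy equivalence. The pair $(Q'',Q')$ is compact and semianalytic, so it can be triangulated. The difference $Q'' \setminus Q'$ is an open disk bundle over $D \setminus F$, and is an oriented manifold of real dimension $2n$. By Lefschetz duality,
$$H_j(D,Q) \simeq H_j(Q'',Q') \simeq H^{2n-j}(D \setminus F).$$
The variety $D \setminus F$ is smooth and affine of dimension $n-1$. So it has no cohomology above degree $n-1$ (\cite{AnFr}), and the last group vanishes for $j \leq n$.
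\end{proof}

\begin{prop}\label{compare}
The map $f$ induces an isomorphism $\pi_1(V) \simeq \pi_1(T)$, and
$$H_j(T,V) \simeq H_{j-3}(D) \quad \text{for } j \leq n.$$
The natural map $H_3(T_o,E) \ra H_3(T,V)$ is an isomorphism.
\end{prop}
\begin{proof}
We obtain $V$ from $Q$ by gluing two copies of $\Sigma$, and $T$ from $D \times [0,1]$ by gluing two copies of $D$. The map $f$ respects these gluings. Since $\pi_1(Q) \simeq \pi_1(D)$ and $\pi_1(\Sigma) \ra \pi_1(D)$ is surjective, van Kampen's theorem gives the same presentation for $\pi_1(V)$ and $\pi_1(T)$.

The gluings also give a relative Mayer--Vietoris sequence
\begin{equation}\label{mv}
H_j(D,Q) \ra H_j(T,V) \ra H_{j-1}(D,\Sigma) \ra H_{j-1}(D,Q).
\end{equation}
The outer terms vanish for $j \leq n$ by Lemma \ref{lef}, and $H_{j-1}(D,\Sigma) \simeq H_{j-3}(D)$ by the Thom isomorphism.

The corresponding sequence over the point $o$ is
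$$H_3(o,Q_o) \ra H_3(T_o,E) \ra H_2(o,\Sigma_o) \ra H_2(o,Q_o).$$
Its first term is $H_2(Q_o)=0$. Its last map is the difference of the two maps $H_1(\Sigma_o) \ra H_1(Q_o)$ given by the boundary circles. Both send the generator to the class of an orbit of (\ref{action}), so the difference is zero. Hence $H_3(T_o,E) \simeq H_2(o,\Sigma_o)$. Finally $H_2(o,\Sigma_o) \ra H_2(D,\Sigma)$ is an isomorphism, since both groups are generated by a fiber disk. The last assertion follows from the naturality of (\ref{mv}).
\end{proof}

We give a name to the hypothesis in Theorem \ref{tool} (3).

\begin{condition}\label{cond}
The map $1-\varphi_*$ is bijective on $H_j(D,\Lambda)$ for $j=1,2,3$.
\end{condition}

\begin{prop}\label{homV}
Suppose that Condition \ref{cond} holds. Then
\begin{enumerate}
\item $H_1(V) \simeq \Lambda$, generated by any loop in $E$ that goes once around $T_o$.
\item $H_2(V) \simeq \Lambda$, generated by $[E]$.
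\item There is a natural surjection $H_1(D) \ra H_3(V)$.
\end{enumerate}
\end{prop}
\begin{proof}
By the Wang sequence, $H_1(T) \simeq \Lambda$ is generated by $T_o$, and $H_2(T)=H_3(T)=0$. So (1) follows from $\pi_1(V) \simeq \pi_1(T)$. The boundary maps
$$H_3(T,V) \ra H_2(V) \quad \text{and} \quad H_3(T_o,E) \ra H_2(E)$$
are isomorphisms, so (2) follows from the last assertion of Proposition \ref{compare}. The boundary map $H_4(T,V) \ra H_3(V)$ is surjective. Since $n \geq 4$, its source is $H_1(D)$.
\end{proof}

\section{Surgery along the elliptic curve}\label{surgery}

By Proposition \ref{homV}, the curve $E$ carries $H_1(V)$ and $H_2(V)$ under Condition \ref{cond}. We now remove both groups by one surgery.

\begin{prop}\label{hopf}
There is a compact complex $n$-fold $X$ with a smooth divisor $H$ such that
\begin{enumerate}
\item $X \setminus H$ is biholomorphic to $V \setminus E$, and punctured neighborhoods of $H$ correspond to punctured neighborhoods of $E$.
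\item $H = (\mbc^m \setminus 0)/\langle B \rangle$ for an expanding linear map $B$.
\item A meridian of $H$ is homotopic in $V$ to a loop in $E$ that goes once around $T_o$.
\item The torus formed by the meridians over a generator of $\pi_1(H)$ is homologous in $V$ to $\pm E$.
\end{enumerate}
\end{prop}

A neighborhood of $E$ need not be biholomorphic to a neighborhood of the zero section in its normal bundle. As in \cite[\S 4]{Vi}, we therefore do the surgery in the smooth category and then show that the complex structure extends.

\begin{proof}
\emph{Step 1: a smooth linearization.}
Choose holomorphic coordinates $z \in \mbc^m$ centered at $o$, and a local holomorphic frame of $M$ of length one at $o$. Then $\theta$ becomes a nowhere vanishing function $\theta(z)$. We can use $(z,x)$ as coordinates near $Q_o$, and the gluing is
$$(z,x) \mapsto \big(\varphi(z),\, x/(t\theta(z))\big).$$
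Choose $\ell$ with $e^{-\ell} = t\theta(0)$, so that $\operatorname{Re} \ell > 0$. Put
$$x = e^{\ell\zeta}, \qquad c = 2\pi i/\ell, \qquad r = \operatorname{Re}(\ell\zeta)/\operatorname{Re}\ell.$$
Then $\operatorname{Im} c > 0$, and $\zeta = r + \rho c$ with $\rho$ real. Define
$$\delta(z,\zeta) = (z, \zeta+c), \qquad \gamma(z,\zeta) = (\varphi(z),\, \zeta+1+h(z)),$$
where $h(z) = -\ell^{-1}\log(\theta(z)/\theta(0))$ and $h(0)=0$. A neighborhood of $E$ is obtained from a neighborhood of $\{z=0,\ -1 \leq r \leq 0\}$ by dividing by $\delta$ and identifying the points near $r=-1$ with their images under $\gamma$.

Let $A = d\varphi_o$ and $\gamma_0(z,\zeta) = (Az,\zeta+1)$. The quotient
$$N = (\mbc^m \times \mbc)/\langle \gamma_0, \delta \rangle$$
is a vector bundle over $E$. We have
$$\gamma\gamma_0^{-1}(z,\zeta) = (z+u(z),\, \zeta+v(z)),$$
where $u = O(|z|^2)$ and $v = O(|z|)$ are holomorphic. Take a smooth function $\beta(r)$ equal to $0$ for $r \leq -2/3$ and to $1$ for $r \geq -1/3$, and put
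$$\Psi(z,\zeta) = (z + \beta(r)u(z),\ \zeta + \beta(r)v(z)).$$
This map commutes with $\delta$, and $\Psi\gamma_0 = \gamma\Psi$ near $r=-1$. It is the identity on $\{z=0\}$, where its differential is invertible. So it induces a diffeomorphism from a tubular neighborhood $N'$ of $E$ in $N$ onto a neighborhood of $E$ in $V$. Let $J$ be the complex structure on $N'$ pulled back from $V$.

Over the strip $-1 \leq r \leq 0$, the $(1,0)$-forms of $J$ are spanned by
$$(I+\beta u_z)\,dz + \beta' u\,dr \quad \text{and} \quad d\zeta + \beta v_z\,dz + \beta' v\,dr.$$
So the $(0,1)$-vectors are spanned by the $\p_{\bar z_i}$ and
$$\xi = \p_{\bar\zeta} + a\,\p_\zeta + b\cdot\p_z,$$
where $a \in \mbc$ and $b \in \mbc^m$ solve
$$(I+\beta u_z)b + \beta' u\,(r_{\bar\zeta} + a r_\zeta) = 0, \qquad a + \beta v_z b + \beta' v\,(r_{\bar\zeta} + a r_\zeta) = 0.$$
Here $r_\zeta$ and $r_{\bar\zeta}$ are constants, and the linear system is invertible at $z=0$. Hence, for small $z$, the solutions $a$ and $b$ depend only on $(z,r)$, are smooth, and are holomorphic in $z$. The equations give
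\begin{equation}\label{orders}
a = O(|z|), \qquad b = O(|z|^2).
\end{equation}

\smallskip
\emph{Step 2: the smooth surgery.}
Choose a matrix $P_0$ with $e^{P_0}=A$. Let $P = P_0 + 2\pi i R\,I$, where $R$ is a large positive integer. The functions
$$s = e^{-\zeta P}z, \qquad w = e^{2\pi i\zeta}$$
identify $(\mbc^m \times \mbc)/\langle\gamma_0\rangle$ with $\mbc^m \times \mbc^*$. In these coordinates
$$\delta(s,w) = (Bs, qw), \qquad q = e^{2\pi i c}, \qquad B = e^{-cP} = q^{-R}e^{-cP_0}.$$
Since $|q|<1$, we have $|Bs| \geq 2|s|$ for all $s$ when $R$ is large. So
$$Y = \big((\mbc^m \setminus 0) \times \mbc\big)/\langle\delta\rangle$$
is a line bundle over the Hopf manifold $H = \{w=0\} = (\mbc^m \setminus 0)/\langle B\rangle$, and $Y \setminus H = N \setminus E$.

A sequence in this common open set approaches $E$ exactly when it has representatives with $|q| \leq |w| \leq 1$ and $s \ra 0$. It approaches $H$ exactly when it has representatives with $1 \leq |s| \leq \|B\|$ and $w \ra 0$. Applying powers of $\delta$ turns either kind of representative into the other. So, as $N''$ runs over the compact neighborhoods of $E$, the sets $(N'' \setminus E) \cup H$ form a basis of compact neighborhoods of $H$. It follows that
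$$X = (V \setminus E) \cup_\Psi \big((N' \setminus E) \cup H\big)$$
is a compact Hausdorff smooth manifold.

\smallskip
\emph{Step 3: extension of the complex structure.}
The vector fields of the coordinates $(z,\zeta)$ are expressed in the coordinates $(s,w)$ by
$$\p_\zeta = 2\pi i\,w\,\p_w - (Ps)\cdot\p_s, \qquad b\cdot\p_z = (e^{-\zeta P}b)\cdot\p_s.$$
Dividing $\xi$ by $-2\pi i\bar w$, we see that the $(0,1)$-vectors of $J$ are spanned by the $\p_{\bar s_i}$ and
$$\p_{\bar w} + a^*\p_w + b^*\cdot\p_s, \qquad a^* = -\frac{w}{\bar w}\,a, \qquad b^* = \frac{a\,Ps - e^{-\zeta P}b}{2\pi i\,\bar w}.$$

We estimate $a^*$ and $b^*$ as $w \ra 0$, with $s$ in a compact set. For each $w$, choose $\zeta = r+\rho c$ in the strip $-1 \leq r \leq 0$. Then $|w| = |q|^\rho$. So there is a constant $\kappa \geq 0$, independent of $R$, such that $\|e^{\pm\zeta P_0}\| = O(|w|^{-\kappa})$. Therefore
$$z = w^R e^{\zeta P_0}s = O(|w|^{R-\kappa}), \qquad e^{-\zeta P} = O(|w|^{-R-\kappa}),$$
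and the same bounds hold for all their derivatives in $s$ and $\zeta$. By (\ref{orders}) we can write $a = \sum z_i a_i(z,r)$ and $b = \sum z_iz_j b_{ij}(z,r)$ with smooth coefficients. Hence $a$ and $e^{-\zeta P}b$ are $O(|w|^{R-3\kappa})$, and so are all their derivatives in the variables $s,\bar s,\zeta,\bar\zeta$. Each derivative in $w$ or $\bar w$ costs one factor $|w|^{-1}$. So the derivatives of $a^*$ and $b^*$ of order $\nu$ in the coordinates $(s,w)$ are
$$O(|w|^{R-3\kappa-1-\nu}).$$

Take $R > 3\kappa + 2n + 4$. Then $a^*$ and $b^*$, extended by zero on $\{w=0\}$, are of class $C^{2n+1}$. So $J$ extends across $H$ as an almost complex structure of class $C^{2n+1}$, which agrees along $H$ with the structure of $Y$. Its Nijenhuis tensor vanishes by continuity. By the Newlander--Nirenberg theorem (\cite{NeNi}), such a structure has local holomorphic coordinates. Thus $X$ is a complex manifold, $H$ is a complex submanifold, and (1) and (2) hold.

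\smallskip
\emph{Step 4: the meridians.}
The universal cover of $Y \setminus H = N \setminus E$ is $(\mbc^m \setminus 0) \times \mbc$. So its fundamental group is $\langle\gamma_0,\delta\rangle \simeq \mbz^2$, and the projection to $E$ is an isomorphism on $\pi_1$. A meridian of $H$ is a circle in the variable $w$. It represents $\gamma_0$, which goes once around $T_o$. This proves (3).

The group $\pi_1(H)$ is generated by the image of $\delta$. So the torus in (4) maps to $E$ by an isomorphism on $\pi_1$, hence with degree $\pm 1$. Inside the tubular neighborhood $N'$, its inclusion is homotopic to this map. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tool} (2) and (3)]
The curve $E$ has real codimension $2m \geq 6$. So the inclusion $V \setminus E \subset V$ is an isomorphism on $\pi_1$ and on $H_j$ for $j \leq 4$. The group $\pi_1(X)$ is the quotient of $\pi_1(X \setminus H) \simeq \pi_1(V)$ by the normal closure of a meridian. By Propositions \ref{compare} and \ref{hopf}, it is the quotient of $\pi_1(T) = \pi_1(D,o) \rtimes \mbz$ by the normal closure of $T_o$. This is (2).

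The manifold $H$ is homotopy equivalent to $S^1 \times S^{2m-1}$, so $H_2(H)=0$. By the Thom isomorphism, the exact sequence of the pair $(X, X \setminus H)$ becomes
\begin{multline*}
0 \ra H_3(V) \ra H_3(X) \ra H_1(H) \xrightarrow{\ \tau_2\ } H_2(V) \ra H_2(X) \\
\ra H_0(H) \xrightarrow{\ \tau_1\ } H_1(V) \ra H_1(X) \ra 0.
\end{multline*}
The maps $\tau_1$ and $\tau_2$ send the generators to the meridian and the torus of Proposition \ref{hopf}. Under Condition \ref{cond}, both maps are isomorphisms by Proposition \ref{homV}. So $H_1(X)=H_2(X)=0$, and $H_3(X) \simeq H_3(V)$ is a quotient of $H_1(D)$.
\end{proof}

\section{Euler number and signature}\label{chern}

The following proposition completes the proof of Theorem \ref{tool}. We write $\sigma$ for the signature.

\begin{prop}\label{numbers}
We have $e(X) = e(F)$. If $n=4$, then $\sigma(X) = -\sigma(F)$.
\end{prop}
\begin{proof}
For a holomorphic circle action on a compact complex manifold, the $\chi_y$-genus is $\sum_i (-y)^{d_i}\chi_y(F_i)$, where the $F_i$ are the fixed components and $d_i$ is the number of negative normal weights along $F_i$ (\cite{Ko}, \cite{HaTa}). For the action (\ref{action}) this gives
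$$\chi_y(V) = -y\,\chi_y(F).$$
Putting $y=-1$ and $y=1$, we get $e(V)=e(F)$ and $\sigma(V) = -\sigma(F)$.

We obtain $X$ from $V$ by replacing a tubular neighborhood of $E$ by one of $H$. Both have Euler number zero, so $e(X)=e(V)$. When $n=4$, both have $H_4=0$, so $\sigma(X)=\sigma(V)$ by Novikov additivity.
\end{proof}

\begin{remark}\label{growth}
If we replace $M$ by $M^{\otimes d}$, then $L$ is replaced by $L^{\otimes d}$. For a smooth $F_d \in |L^{\otimes d}|$, the adjunction formula gives
$$e(F_d) = \int_D \frac{dL}{1+dL}\,c(D) = (-1)^{m-1}L^m\,d^m + O(d^{m-1}).$$
Since $L^m>0$, we have $|e(F_d)| \ra \infty$.
\end{remark}

\section{3-connected manifolds and $K3$ surfaces}\label{k3}

\begin{proof}[Proof of Theorem \ref{main} for $n \neq 4,6$]
First let $n = 2r+1$ with $r \geq 2$. With the notation of Section \ref{quick}, put
$$D = S^r, \quad \varphi = g \times \cdots \times g, \quad o = (o_S,\dots,o_S), \quad M = M_S \boxtimes \cdots \boxtimes M_S.$$
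Then $L$ is very ample. So for each $d \geq 1$, a general $F_d \in |L^{\otimes d}|$ is smooth and avoids $o$. The manifold $D$ is simply connected, $H_3(D,\mbz)=0$ and $H_2(D,\mbz) = H_2(S,\mbz)^{\oplus r}$. So Condition \ref{cond} holds over $\mbz$ by Theorem \ref{mcm}. Theorem \ref{tool}, applied to $M^{\otimes d}$ and $F_d$, gives a simply connected $n$-fold $X_d$ with
$$H_2(X_d,\mbz) = H_3(X_d,\mbz) = 0.$$
It is 3-connected by the Hurewicz theorem, and $|e(X_d)| \ra \infty$ by Remark \ref{growth}.

Now let $n \geq 8$ be even. Then $n-3$ is odd and at least five, so we have the manifolds $X_d$ in dimension $n-3$. Give $S^6$ a complex structure (\cite{En}, \cite[Theorem 1.1]{Vi}). The product $X_d \times S^6$ is 3-connected and has Euler number $2e(X_d)$.
\end{proof}

\section{4-folds, 6-folds and abelian varieties}\label{abel}

When $n=4$, no simply connected $D$ satisfies Condition \ref{cond}. Indeed, by the condition and Poincar\'e duality, $\varphi$ fixes no non-zero class in $H^2(D,\mbq)$ or $H^4(D,\mbq)$. So $c_1(D)$ and $c_2(D)$ are torsion, and $D$ is covered by an abelian variety by Yau's theorem. We therefore take $D$ to be abelian, and remove the contribution of $H_1(D)$ to $H_3(X)$ by an involution.

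\begin{prop}\label{quot}
Let $D$ be an abelian variety of dimension $m \geq 3$, and let $\varphi$ be a group automorphism of $D$. Suppose that Condition \ref{cond} holds over $\mbq$ and that $1-\varphi_*$ is bijective on $H_1(D,\mbz)$. Let $M_0$ be a line bundle such that $L_0 = M_0 \otimes \varphi^*M_0^{-1}$ is ample. Then there is a compact connected complex $(m+1)$-fold $Z$ such that
\begin{enumerate}
\item $\pi_1(Z) = \mbz/2$ and $b_1(Z)=b_2(Z)=b_3(Z)=0$.
\item $e(Z) = (-2)^{m-1}L_0^m$.
\item $\sigma(Z) = e(Z)/3$ if $m=3$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $o=0$ and $M = M_0 \otimes [-1]^*M_0$, so that $L = L_0 \otimes [-1]^*L_0$. Exchanging the two factors lifts $[-1]$ to an involution $\epsilon$ of $M$, which is the identity on the fibers over the 2-torsion points. We also write $\epsilon$ for the induced involutions of $\varphi^*M^{-1}$ and $L$. We give $M$ the $\epsilon$-invariant metric induced by a real-analytic metric on $M_0$.

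The invariant sections of $L$ have no common zero. To see this, take a non-zero section $\eta$ of $L_0$, and let $\eta_a$ be its translate by $a \in D$. It is a section of $L_0 \otimes P_a$ for some $P_a \in \Pic^0(D)$. Since $P_a \otimes [-1]^*P_a$ is trivial, $\eta_a \otimes [-1]^*\eta_a$ is a section of $L$. It is invariant under the exchange of factors. This exchange coincides with $\epsilon$, since both lifts of $[-1]$ are the identity over $0$. For a given point $p$ and general $a$, the section $\eta_a$ vanishes at neither $p$ nor $-p$. This proves the claim. By Bertini's theorem, we can choose an invariant section $\theta$ whose divisor $F$ is smooth and contains no 2-torsion point.

Construct $V$ and $X$ from these data. The formula
$$\iota(p,x,y) = (-p,\, -\epsilon x,\, -\epsilon y)$$
defines a holomorphic involution of $V$. It preserves each boundary component of $Q$. So a fixed point would have $2p=0$ and $x=y=0$, which is impossible because $\theta(p) \neq 0$ there. Hence $\iota$ acts freely on $V$.

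We check that $\iota$ extends to $X$. In the proof of Proposition \ref{hopf}, take linear coordinates $z$ and an $\epsilon$-invariant frame of $M$. Then $u=0$, the functions $\theta$ and $v$ are even, and $\iota(z,\zeta) = (-z, \zeta+c/2)$. So $\iota$ commutes with $\Psi$, and
$$\iota(s,w) = (B's,\, e^{\pi i c}w), \qquad B' = -e^{-cP/2}, \qquad B'^2 = B.$$
This extends smoothly across $H$. The extension preserves $J$ by continuity, so it is holomorphic. A fixed point on $H$ would give $B's = B^js$ for some $s \neq 0$ and $j \in \mbz$. Then $B^{2j-1}s = s$, which is impossible since $B$ is expanding. Thus $\iota$ acts freely on $X$, and we let $Z = X/\langle\iota\rangle$.

By Theorem \ref{tool}, $X$ is simply connected and $b_2(X)=0$. The map $f$ is equivariant for $\iota$ and $[-1]$, and $\iota$ preserves the orientation of the fibers of $\Sigma$. So the surjection $H_1(D,\mbq) \ra H_3(X,\mbq)$ is equivariant, and $\iota$ acts by $-1$ on $H_3(X,\mbq)$. Since $H_j(Z,\mbq) \simeq H_j(X,\mbq)^\iota$, this proves (1).

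The tangent bundle of $D$ is trivial and $L$ is numerically $2L_0$. So
$$e(F) = (-1)^{m-1}L^m = (-1)^{m-1}2^mL_0^m.$$
If $m=3$, then $c_1^2(F) = c_2(F) = L^3$, so $\sigma(F) = -L^3/3$. The Euler number and the signature are multiplicative in finite covers. So (2) and (3) follow from Proposition \ref{numbers}.
\end{proof}

It remains to find the automorphisms. Let $C$ be an elliptic curve and $D = C^m$. Let $\varphi$ be given by the companion matrix of a monic polynomial $\psi \in \mbz[x]$ of degree $m$ with $\psi(0) = \pm 1$. Then $H_1(D,\mbz) = \mbz^m \otimes H_1(C,\mbz)$. So the eigenvalues of $\varphi_*$ on $H_j(D) = \bigwedge^j H_1(D)$ are the products of $j$ roots of $\psi$, in which each root is used at most twice.

\begin{proof}[Proof of Theorem \ref{main} for $n=4$]
Take $\psi = x^3-x+1$. Its roots satisfy
$$\lambda_1+\lambda_2+\lambda_3 = 0, \qquad \lambda_1\lambda_2\lambda_3 = -1.$$
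Since $\psi(0)=\psi(1)=\psi(-1)=1$, the numbers $\lambda_i$ and $1 \pm \lambda_i$ are algebraic units. For $\{i,j,l\} = \{1,2,3\}$, so are
$$1-\lambda_i^2 \quad \text{and} \quad 1-\lambda_i\lambda_j = (1+\lambda_l)/\lambda_l.$$
Hence $1-\varphi_*$ is bijective on $H_1(D,\mbz)$ and $H_2(D,\mbz)$. The eigenvalues of $1-\varphi_*$ on $H_3(D)$ are
$$1-\lambda_1\lambda_2\lambda_3 = 2 \quad \text{and} \quad 1-\lambda_i^2\lambda_j = -\lambda_j/\lambda_l,$$
which are non-zero. So Proposition \ref{quot} applies to $\varphi$.

The map $1-\varphi^*$ is an automorphism of the Hodge structure $H^2(D,\mbz)$, so it is bijective on $\NS(D)$. Given $k \geq 1$, we can therefore choose $M_0$ so that $L_0$ has the class of a product polarization of degrees $(1,1,k)$. Then $L_0^3 = 6k$, and we get a 4-fold $Z_k$ with
$$\pi_1 = \mbz/2, \qquad b_1=b_2=b_3=0, \qquad e = 24k, \qquad \sigma = 8k.$$
So $b_4(Z_k) = 24k-2$, and the intersection form has $16k-1$ positive and $8k-1$ negative eigenvalues.

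The intersection form on $H^4(Z_k,\mbz)$ modulo torsion is unimodular and indefinite. So it is either diagonal with entries $\pm 1$, or a sum of hyperbolic planes and copies of $\pm E_8$. In both cases it is equivalent over $\mbq$ to a diagonal form with entries $\pm 1$. The rational cohomology of $Z_k$ lies in degrees $0$, $4$ and $8$, so this form determines the ring. Hence
$$H^*(Z_k,\mbq) \simeq H^*(M_{16k-1,\,8k-1},\mbq)$$
as graded rings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=6$]
Take $\psi = x^5-x-1$. It is irreducible modulo $5$, and it factors as $(x^2+x+1)(x^3+x^2+1)$ modulo $2$. So its Galois group is the symmetric group on the five roots. Since $\psi(1)=-1$, the map $1-\varphi_*$ is bijective on $H_1(D,\mbz)$.

Suppose that $1$ is an eigenvalue of $\varphi_*$ on $H_j(D)$ for some $j \in \{1,2,3\}$. The corresponding product contains some root $\lambda$ with exponent $a \in \{1,2\}$, and it omits two distinct roots $\lambda'$ and $\lambda''$. Applying the transpositions $(\lambda\ \lambda')$ and $(\lambda\ \lambda'')$, we get $\lambda^a = (\lambda')^a = (\lambda'')^a$. This is impossible for three distinct numbers. So Condition \ref{cond} holds over $\mbq$.

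In particular, the image of $1-\varphi^*$ has finite index in $\NS(D)$, and we can choose $M_0$ with $L_0$ ample. Proposition \ref{quot}, applied to $M_0^{\otimes d}$, gives 6-folds with $\pi_1 = \mbz/2$, $b_1=b_2=b_3=0$ and $e = 16\,d^5L_0^5$ for all $d \geq 1$.
\end{proof}

\end{document}
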